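\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tH}{\widetilde H}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Centrality in higher degrees}
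\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20H05, 11F75; Secondary 22E40, 20E42}

\begin{abstract}
We prove a congruence subgroup property in higher degrees: the adelic
group acts trivially on the torsion cohomology at infinite level below
the rank. The result covers all arithmetic lattices, cocompact or not,
in simple groups of types $B$, $C$, $E_7$, $E_8$, $F_4$ and $G_2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper extends the centrality of the congruence subgroup kernel
from the first cohomology of an arithmetic group to its higher
cohomology.

Let $K$ be a number field and $S$ a finite set of places containing the
archimedean ones. Let $G$ be a connected, simply connected, absolutely
almost simple $K$-group which is isotropic over $K_w$ for some
$w\in S$. It may be anisotropic over $K$. For a finite abelian group
$\Lambda$, put
\[ \tH^i(\Lambda)=\varinjlim_{\G} H^i(\G,\Lambda), \]
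where $\G$ runs over the $S$-congruence subgroups of $G(K)$. The adelic
group $G(\A_S)$ acts on this limit (see Section 2). If $C$ is the
congruence subgroup kernel, then $\tH^1(\Lambda)=\Hom(C,\Lambda)$.
Centrality of $C$ therefore implies that the action in degree one is
trivial.

Call a quadratic $K$-algebra $E$ {\it admissible} in either of the
following cases, and define $r_E$ as indicated:
\begin{itemize}
\item $E$ is a field in which some place of $S$ splits, and
$r_E=\rank_E G$;
\item $E=K\times K$ and $|S|\geq 2$, and $r_E=2\rank_K G$.
\end{itemize}

\begin{theorem}\label{main}
Let $E$ be admissible. For every finite abelian group $\Lambda$ and
every $i<r_E$, the group $G(\A_S)$ acts trivially on $\tH^i(\Lambda)$.
\end{theorem}

For most types, $E$ can be chosen so that $r_E$ is the rank at any given
place of $S$.

\begin{corollary}\label{realrank}
Let $w\in S$. Suppose that $G$ is one of the following:
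\begin{enumerate}
\item any group of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$;
\item $SU(h)$, for a hermitian form $h$ over a quadratic extension of $K$;
\item $Spin(q)$, for a quadratic form $q$ which is not hyperbolic over
$K_w$.
\end{enumerate}
Then there is an admissible $E$ with $r_E=\rank_{K_w}G$. Hence $G(\A_S)$
acts trivially on $\tH^i(\Lambda)$ for all $i<\rank_{K_w}G$.
\end{corollary}

By the arithmeticity theorem of Margulis this applies, up to isogeny and
commensurability, to every lattice in a simple real or $p$-adic group of
higher rank whose type is listed in (1). For groups isotropic over $K$,
the case $E=K\times K$ reads as follows.

\begin{corollary}\label{twice}
If $|S|\geq 2$, then $G(\A_S)$ acts trivially on $\tH^i(\Lambda)$ for
all $i<2\rank_K G$.
\end{corollary}

For $SL_n(\Z[1/p])$, and for $SL_n$ over the integers of a real
quadratic field, this is the whole range $i<2n-2$ below the $S$-rank.

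There are two consequences at finite level. Fix a prime $\ell$ and an
embedding $G\subset SL_k$. For a nonzero ideal $\fa$ of the ring $\cO_S$
of $S$-integers, let $\G(\fa)$ be the principal congruence subgroup and
$\omega(\fa)$ the number of distinct primes dividing $\fa$.

\begin{corollary}\label{growth}
Let $E$ be admissible and $i<r_E$. There is a constant $c$, independent
of $\fa$, such that
\[ \dim H^i(\G(\fa),\F_\ell)\leq c\,(1+\omega(\fa))^{2i}. \]
\end{corollary}

So these dimensions are at most polylogarithmic in the index, and they
are bounded in a $p$-adic tower.

Next let $\G$ be any $S$-congruence subgroup. Let $\mathbb T$ be the
spherical Hecke algebra over $\F_\ell$ at the places outside a finite
set which contains $S$, the places above $\ell$, and all places where
the level is not hyperspecial. Let $\fm_0\subset\mathbb T$ be the kernel
of the degree map.

\begin{corollary}\label{hecke}
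Let $E$ be admissible. Then $H^i(\G,\F_\ell)_\fm=0$ for $i<r_E$ and for
every maximal ideal $\fm\neq\fm_0$. In particular, for torsion-free
$\G$:
\begin{enumerate}
\item If $G$ and $w$ are as in Corollary \ref{realrank}, $w$ is finite,
and $G$ is anisotropic at the other places of $S$, then
$H^*(\G,\F_\ell)_\fm$ is concentrated in degree $\rank_{K_w}G$.
\item If $G=SL_3$, $K$ is real quadratic, $S$ consists of the two real
places, and $\fm$ does not occur in the cohomology of the Borel--Serre
boundary, then $H^*(\G,\F_\ell)_\fm$ is concentrated in degrees $4,5,6$.
\end{enumerate}
\end{corollary}

Part (1) is a mod $\ell$ form of Garland's vanishing theorem \cite{Ga}.
Part (2) gives, for this group, the range of degrees predicted by
Calegari and Geraghty \cite{CG}. Neither part has any condition on
$\ell$.

The proof uses the action of $G(K)$ on the Tits building of $G$ over
$E$. We use only simplices which are $v$-adically close to one generic
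chamber, for a place $v\notin S$. Their stabilisers contain units which
are close to finitely many fixed elements, and this produces one explicit
operator which kills the homology at every deep level. The following
statement turns such an operator into the triviality of a subgroup. We
write $[X]$ for the element of a group ring defined by $X$.

\begin{theorem}\label{local}
Let $\mathcal G$ be a compact $p$-adic Lie group whose Lie algebra is
simple over $\Q_p$, and let $\fL$ be a $\mathcal G$-stable lattice in
this Lie algebra. Let $X_1,\dots,X_r\in\fL$ be nonzero and let $m\geq1$.
There is an integer $c\geq 0$ with the following property. For every $D\geq1$,
if a module over $\F_\ell[\fL/p^D\fL]$ is killed by
\[ \prod_{\alpha=1}^r\big([\Ad(g)X_\alpha]-1\big)^m
\quad\text{for all } g\in\mathcal G, \]
then $p^c\fL$ acts trivially on it.
\end{theorem}

Sections 2 and 3 prepare the cohomology and the building. The operator
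is constructed in Section 4. Both theorems are proved in Section 5, and
the corollaries in Section 6.

\begin{remark}
In degree one, centrality is due to Serre \cite{Se} for $SL_2$ and to
Raghunathan \cite{R1,R2} for isotropic groups. For many anisotropic
groups it is due to Kneser, Rapinchuk and Tomanov; see the survey
\cite{PR2}, and \cite{Ra} for recent progress. Our starting point is
Venkataramana's proof \cite{V} of Raghunathan's theorem. Following
Serre, he shows that an infinite group of units acts trivially, using
the open cell of a pair of opposite parabolic subgroups. For
$E=K\times K$ and $K$-rank one, the complex used below is the graph of
such pairs. We do not need primes in arithmetic progressions, because
Theorem \ref{local} allows the power of the unit to be arbitrary.
\end{remark}

\begin{remark}
In higher degrees, the closest earlier result is that of Calegari and
Emerton \cite{CE}, who proved triviality for $SL_n$ when $n$ is large
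compared with the degree. Calegari and Venkatesh \cite{CV} proposed
Eisenstein statements below the $S$-rank as higher forms of the
congruence subgroup property. For compact quotients, the vanishing
theorems for torsion known to us in degrees at least two concern Shimura
varieties and generic Hecke eigenvalues, as in \cite{CS}. With real or
unitary coefficients, vanishing below the rank is given by
\cite{Ga,BW,BaS}.

Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved that
homology grows sublinearly in the index below the rational rank.
Sublinear growth for cocompact lattices is known in degree one
\cite{Fr,FMW}. Corollary \ref{growth} includes cocompact lattices, and
for congruence subgroups it replaces sublinear bounds by polylogarithmic
ones.
\end{remark}

\begin{remark}
Several ingredients have precedents. The use of a Tits building with
infinite stabilisers to control homology is in \cite{ABFG}. Twice the
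rank appears in Monod's work on bounded cohomology \cite{Mo}, and a pair
of Tits buildings in \cite{GKR}. Actions on the building over a
quadratic extension are the subject of Phan theory \cite{BGHS}. Theorem
\ref{local} is in the spirit of Howe's Kirillov theory \cite{Ho}.
\end{remark}

\begin{remark}
The range in Corollary \ref{realrank} cannot be enlarged in general:
suitable cocompact lattices in $SO(a,b)$, $a>b$, have non-invariant
classes in degree $b$ \cite{MR}. On the other hand, we do not reach the
$S$-rank in general when several places of $S$ contribute to it. We
obtain nothing for $SL_1(D)$, with $D$ a division algebra, since there
$r_E\leq1$. In degree one our theorem concerns only the abelianisation
of $C$.
\end{remark}

\section{Generalities}

\subsection{Cohomology at infinite level}

Let $\A_S$ be the restricted product of the fields $K_v$, $v\notin S$.
An {\it $S$-congruence subgroup} is a group $G(K)\cap U$, with $U$
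compact and open in $G(\A_S)$. These groups are of type $FP_\infty$
\cite{BS}. By strong approximation \cite[Theorem 7.12]{PR1}, $G(K)$ is
dense in $G(\A_S)$.

The group $G(K)$ acts on $\tH^i(\Lambda)$ by conjugation, and a class
which comes from $\G$ is fixed by $\G$. So the action extends uniquely
to an action of $G(\A_S)$ with open stabilisers.

\begin{notation}
We fix an admissible algebra $E$ and write $r=r_E$. There is nothing to
prove in degree zero, so we assume that $r\geq2$. Let $t\mapsto\bar t$
be the nontrivial $K$-automorphism of $E$. By Dirichlet's unit theorem,
admissibility means that $E$ contains an $S$-unit $\epsilon$ of infinite
order with $\epsilon\bar\epsilon=1$. We fix one.
\end{notation}

\begin{lemma}\label{simple}
For $v\notin S$, the group $G(K_v)$ is perfect and has no proper open
normal subgroup.
\end{lemma}

\begin{proof}
If $G$ were anisotropic over $K_v$, it would be the norm one group of a
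division algebra over $K_v$ \cite[Theorem 6.5]{PR1}. Such a group has
rank at most one over a quadratic extension of $K_v$, which contradicts
$r\geq2$. So $G$ is isotropic over $K_v$. Then $G(K_v)$ is generated by
its unipotent elements, and its proper normal subgroups are central
\cite[Section 7.2]{PR1}.
\end{proof}

\subsection{The tower at one place}

\begin{notation}
Fix a prime $\ell$ and a place $v\notin S$, of residue characteristic
$p$. We allow $\ell=p$. Homology and cohomology have coefficients in
$\F_\ell$ unless otherwise indicated. With $\fg$ the Lie algebra of
$G\subset SL_k$, put
\[ \fL=\fg(K_v)\cap M_k(\cO_v),\qquad
G_n=G(K_v)\cap\big(1+p^nM_k(\cO_v)\big)\quad(n\geq2). \]
Fix a compact open subgroup $U^v$ of $G(\A_{S\cup\{v\}})$, and put
\[ \G_n=G(K)\cap G_nU^v,\qquad \pi^i=\varinjlim_n H^i(\G_n). \]
\end{notation}

The exponential maps $p^n\fL$ bijectively onto $G_n$, and
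$[G_m,G_n]\subset G_{m+n}$. If $D\geq2$ and $n>2D$, the map
$X\mapsto\exp(p^{n-D}X)$ induces a $G_2$-equivariant isomorphism
\begin{equation}\label{layer}
\fL/p^D\fL\simeq G_{n-D}/G_n.
\end{equation}
For $a\geq1$ and large $n$, restriction gives
\begin{equation}\label{res}
H^a(G_n)\stackrel{0}{\longrightarrow}H^a(G_{n+1}).
\end{equation}
Indeed, both groups vanish if $\ell\neq p$. If $\ell=p$, then $H^*(G_n)$
is the exterior algebra on $H^1(G_n)$ by Lazard \cite[V.2.2]{La}, and
$G_{n+1}$ is the Frattini subgroup of $G_n$.

By strong approximation, $\G_m/\G_n=G_m/G_n$ for $m\leq n$. Thus
$G_2/G_n$ acts on $H_*(\G_n)$ and $H^*(\G_n)$. The dense subgroup
$G(K)\cap U^v$ of $G(K_v)$ acts on $\pi^i$, and this action extends to
$G(K_v)$ as before. The direct limit of the $\pi^i$ over all $U^v$ is
$\tH^i(\F_\ell)$. In the limit, the Hochschild--Serre spectral sequences
give
\begin{equation}\label{HS}
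E_2^{a,b}(n)=H^a(G_n,\pi^b)\Longrightarrow H^{a+b}(\G_n),
\end{equation}
compatibly with restriction from $n$ to $n+1$.

\subsection{Elements central modulo a unipotent group}

Put $\bG=R_{E/K}(G_E)$. This is a semi-simple $K$-group of $K$-rank $r$.
Let $e$ be the dimension over $\Q$ of its Lie algebra, and let $N_0$ be
the order of $GL_{2^e}(\F_\ell)$.

\begin{lemma}\label{unip}
Let $Q\subset\bG$ be a $K$-subgroup and $V$ a normal unipotent
$K$-subgroup of $Q$. Suppose that $z\in Q(K)$ is central modulo $V$ and
normalises a subgroup $\Theta\subset Q(K)$. If $N_0$ divides $M$, then
$(z^M-1)^{j+1}$ kills $H_j(\Theta)$.
\end{lemma}

\begin{proof}
The group $\Theta_1=\Theta\cap V(K)$ has a central series whose
quotients are torsion-free abelian groups of total rank at most $e$. The
homology of a torsion-free abelian group $L$ is the exterior algebra on
$L/\ell L$, and $\dim L/\ell L\leq\rank L$. Hence
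$\dim H_*(\Theta_1)\leq2^e$, and $z^M$ acts trivially on
$H_*(\Theta_1)$. It also acts trivially on the group $\Theta/\Theta_1$.
So it acts trivially on every term $H_a(\Theta/\Theta_1,H_b(\Theta_1))$
of the Hochschild--Serre spectral sequence. The resulting filtration of
$H_j(\Theta)$ has $j+1$ steps.
\end{proof}

\section{The Tits building over $E$}

\subsection{A generic chamber}

For the structure theory used here we refer to \cite{BT}. Let $\Delta$
be the Tits building of $\bG$ over $K$. It has dimension $r-1$, and
$\bG(K)=G(E)$ acts on it preserving types. Its chambers are the
$K$-points of a projective variety $\cB$, the conjugacy class of the
minimal parabolic $K$-subgroups of $\bG$. These points are Zariski dense
in $\cB$. We write the conjugation action of $g$ on $\cB$ as
$B\mapsto gB$.

The automorphism of $E$ defines an involution $\iota$ of $\bG$ with
fixed group $G$. Over $\overline K$ we have $\bG=G\times G$, and $\iota$
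exchanges the factors. The class $\cB$ is stable under $\iota$ and under
opposition. Its points are therefore the products $B_1\times B_2$ of two
parabolic subgroups of $G$ of one fixed self-opposite type. Such a
product is opposite to its image under $\iota$ exactly when $B_1$ is
opposite to $B_2$. These products form a dense open subset of $\cB$,
which is a single orbit of $G$.

\begin{notation}
Fix a chamber $B$ such that $\iota B$ is opposite to $B$. The Levi
subgroup $L=B\cap\iota B$ is stable under $\iota$, and so is its maximal
split torus $A$. Let $\Sigma$ be the set of the $r$ simple roots of $A$
determined by $B$. For $\alpha\in\Sigma$, let $\lambda_\alpha$ be a
cocharacter of $A$ which is a positive multiple of the fundamental
coweight. Let $P_\alpha\supset B$ be the maximal parabolic subgroup
which it defines, and put $Q_\alpha=P_\alpha\cap\iota P_\alpha$.
\end{notation}

A $K$-cocharacter $\lambda$ of $\bG$ is the same as an $E$-cocharacter
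of $G_E$. So it extends to a homomorphism
$R_{E/K}\mathbb G_m\ra\bG$, and $\lambda(t)$ makes sense for
$t\in E^\times$. If $\bar\lambda$ denotes the cocharacter
$\iota\circ\lambda$, then $\iota(\lambda(t))=\bar\lambda(\bar t)$.
Define
\[ z_\alpha=\lambda_\alpha(\epsilon)\cdot
\iota\big(\lambda_\alpha(\epsilon)\big)
=(\lambda_\alpha-\bar\lambda_\alpha)(\epsilon). \]

\begin{lemma}\label{z}
The element $z_\alpha$ lies in $G(K)$, has infinite order, and is
central in $L$. It is central in $Q_\alpha$ modulo a normal unipotent
$K$-subgroup $V_\alpha$.
\end{lemma}

\begin{proof}
Both factors of $z_\alpha$ are central in $L$, and $\iota$ exchanges
them. Hence $z_\alpha$ is fixed by $\iota$. Since $\iota B$ is opposite
to $B$, the cocharacter $-\bar\lambda_\alpha$ is dominant. So
$\lambda_\alpha-\bar\lambda_\alpha\neq0$, and $z_\alpha$ has infinite
order.

The element $\lambda_\alpha(\epsilon)$ lies in $Q_\alpha$ and is central
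in $P_\alpha$ modulo the unipotent radical $R_u(P_\alpha)$. Its
commutators with $Q_\alpha$ thus lie in the normal unipotent subgroup
$Q_\alpha\cap R_u(P_\alpha)$ of $Q_\alpha$. We take for $V_\alpha$ the
product of this subgroup and its image under $\iota$.
\end{proof}

\begin{lemma}\label{conj}
Let $g\in G(K_v)$ be such that $gB$ is defined over $K$. Then
$gQ_\alpha g^{-1}$ and $gV_\alpha g^{-1}$ are defined over $K$. The
element $y=gz_\alpha g^{-1}$ lies in $G(K)$ and fixes the chamber $gB$.
Every $S$-congruence subgroup contains a positive power of $y$.
\end{lemma}

\begin{proof}
As $\iota$ fixes $g$, the conjugate of the pair $(B,\iota B)$ by $g$ is
$(gB,\iota(gB))$. This is a pair of opposite minimal parabolic
$K$-subgroups, so it is also the conjugate of $(B,\iota B)$ by some
$h\in\bG(K)$. Then $h^{-1}g\in L(K_v)$. The group $L$ centralises
$z_\alpha$ and normalises $Q_\alpha$ and $V_\alpha$, so we may replace
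$g$ by $h$ in the three conjugates. In particular
$y\in\bG(K)\cap G(K_v)=G(K)$.

Finally, $y$ is the image of the $S$-unit $\epsilon$ under a
$K$-homomorphism $R_{E/K}\mathbb G_m\ra\bG$. It therefore lies in a
compact subgroup of $G(\A_S)$, and every open subgroup contains a positive power
of it.
\end{proof}

After replacing $\epsilon$ by a power, we may assume that all the
$z_\alpha$ lie in $G_2$. We then write
\begin{equation}\label{X}
z_\alpha=\exp(X_\alpha),\qquad 0\neq X_\alpha\in\fL.
\end{equation}
The elements $X_\alpha$ are fixed from now on.

\subsection{Chambers close to $B$}

The $G$-orbit of $B$ is open in $\cB$, so the orbit map is a submersion.
Hence the sets $G_mB$, $m\geq2$, form a basis of open neighbourhoods of
$B$ in $\cB(K_v)$. Let $\Delta_m\subset\Delta$ be the subcomplex formed
by the chambers in $\cB(K)\cap G_mB$ and their faces. It is stable under
$\G_m$.

\begin{lemma}\label{fill}
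For every $m\geq2$ there is $m'\geq m$ such that every reduced cycle of
degree at most $r-2$ in $\Delta_{m'}$ is a boundary in $\Delta_m$.
\end{lemma}

\begin{proof}
We first find an apartment which contains $B$ and lies in $\Delta_m$.
Start with any apartment $\cA_0$ containing $B$. Being opposite to a
given chamber is a nonempty Zariski open condition, so there is a
chamber $B^*$ opposite to all the chambers of $\cA_0$. The map
$u\mapsto uB$ identifies $R_u(B^*)$ with the variety of points opposite
to $B^*$. In the maximal split torus of $B\cap B^*$, choose a $K$-point
$a$ such that conjugation by $a$ contracts $R_u(B^*)(K_v)$. Then $a$
fixes $B$, and $a^jb$ tends to $B$ for every chamber $b$ of $\cA_0$. For
large $j$, the apartment $\cA=a^j\cA_0$ contains $B$, and all its
chambers lie in the open set $G_mB$.

Let $B'$ be the chamber of $\cA$ opposite to $B$. A chamber $b$ close to
$B$ has the form $u_bB$, with $u_b\in R_u(B')(K)$ close to $1$ in the
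$v$-adic topology. Hence, if $m'$ is large, then for every chamber $b$
of $\Delta_{m'}$ the apartment $u_b\cA$ contains $b$ and $B'$ and lies
in $\Delta_m$.

Now take a cycle of degree at most $r-2$ in $\Delta_{m'}$. It is
supported on proper faces of finitely many chambers $b$. Give $\Delta$
its standard CAT(1) metric \cite[Chapter 12]{AB}, and let $o$ be the
barycentre of $B'$. The antipodes of $o$ are interior points of
chambers, so the support contains none of them. Each point $x$ of the
support is therefore joined to $o$ by a unique shortest geodesic, which
depends continuously on $x$. If $x$ lies in $b$, this geodesic lies in
$u_b\cA$. So the support contracts to $o$ inside a finite subcomplex of
$\Delta_m$.
\end{proof}

\section{An application of the unit theorem}

The aim of this section is the following proposition. By \eqref{layer},
$H_i(\G_n)$ is a module over $\F_\ell[\fL/p^D\fL]$ when $n>2D$.

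\begin{proposition}\label{operator}
Let $D\geq2$. For all sufficiently large $n$ and all $i<r$, the module
$H_i(\G_n)$ is killed by
\[ \prod_{\alpha\in\Sigma}\big([X_\alpha]-1\big)^{r^2}. \]
\end{proposition}

It is essential that the elements $X_\alpha$ and the exponent do not
depend on $D$. Only the lower bound for $n$ does.

\subsection{A subcomplex with finitely many orbits}

For a group $\G$ acting on a complex $Y$, we write $H_*^\G(Y)$ for the
equivariant homology.

\begin{lemma}\label{Y}
There are an integer $m_0\geq D$ and a subcomplex $Y\subset\Delta_D$,
stable under $\G_{m_0}$ and with finitely many orbits of simplices, such
that the natural map
\[ H_i^{\G_n}(Y)\ra H_i(\G_n) \]
is surjective for all $i<r$ and all $n\geq m_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{fill}, there are integers
$m_0\geq m_1\geq\dots\geq m_{r-1}=D$ such that, for $0\leq j\leq r-2$,
every reduced $j$-cycle in $\Delta_{m_j}$ bounds in $\Delta_{m_{j+1}}$.
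The group $\G'=\G_{m_0}$ preserves all these complexes. Let $F$ be a
resolution of $\F_\ell$ by finitely generated free
$\F_\ell[\G']$-modules, and let $F'$ be its part in degrees at most
$r-1$.

We define equivariant maps $f_j:F_j\ra C_j(\Delta_{m_j})$ for $j\leq
r-1$ by induction. Choose $f_0$ compatible with the augmentations. If
$x$ is a basis element of $F_{j+1}$, then $f_j(\partial x)$ is a reduced
cycle in $\Delta_{m_j}$, and we let $f_{j+1}(x)$ be a chain in
$\Delta_{m_{j+1}}$ with this boundary. The images of the basis elements
involve finitely many simplices. Let $Y$ consist of their
$\G'$-translates and the faces of these. We obtain an equivariant chain
map $f:F'\ra C_*(Y)$.

Choose an equivariant diagonal map $F\ra F\otimes F$, and consider
\[ F'\longrightarrow F\otimes F'
\stackrel{1\otimes f}{\longrightarrow}F\otimes C_*(Y)
\longrightarrow F, \]
where the last arrow is given by the augmentation of $C_*(Y)$. The
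composite lifts the identity of $\F_\ell$, so it is equivariantly
homotopic to the inclusion $F'\subset F$. After taking
$\G_n$-coinvariants, that inclusion is surjective on homology in degrees
at most $r-1$. The last arrow induces the map in the lemma, which is
therefore surjective in these degrees.
\end{proof}

\subsection{Proof of Proposition \ref{operator}}

Keep $Y$ and $\G'=\G_{m_0}$ as above.

Let $\sigma$ be a simplex of $Y$. It is a face of a chamber $g_\sigma B$
with $g_\sigma\in G_D$. Its parabolic subgroup is contained in
$g_\sigma P_\alpha g_\sigma^{-1}$ for some $\alpha=\alpha(\sigma)$. Put
\[ y_\sigma=g_\sigma z_{\alpha(\sigma)}g_\sigma^{-1}. \]
We make these choices for representatives of the finitely many
$\G'$-orbits. For any other simplex we write it as $\gamma\sigma$, with
$\sigma$ a representative and $\gamma\in\G'$, and take
$g_{\gamma\sigma}=\gamma g_\sigma\in G_D$ and
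$\alpha(\gamma\sigma)=\alpha(\sigma)$. By Lemma \ref{conj}, there is
then a single integer $N_1\geq1$ with $y_\sigma^{N_1}\in\G'$ for all
$\sigma$. Put $N=N_0N_1$.

Let $n\geq m_0$, and let $\G_{n,\sigma}$ be the stabiliser of $\sigma$
in $\G_n$. Its elements are fixed by $\iota$, so it is contained in the
$K$-group $g_\sigma Q_{\alpha(\sigma)}g_\sigma^{-1}$. It is normalised
by $y_\sigma^{N_1}$, which lies in $\G'$ and fixes $\sigma$. Lemmas
\ref{unip}, \ref{z} and \ref{conj} now show that
\begin{equation}\label{cell}
(y_\sigma^M-1)^r\,H_b(\G_{n,\sigma})=0
\qquad\text{if } b<r \text{ and } N\mid M.
\end{equation}

Take $n>2D$ so large that $n-D$ is at least $m_0$ and at least the
$p$-adic valuation of $N$. Then there is a multiple $M$ of $N$ with
$M\equiv p^{n-D}\pmod{p^n}$. By \eqref{X}, the element $z_\alpha^M$ lies
in $G_{n-D}$, and its class $s_\alpha\in G_{n-D}/G_n$ corresponds to
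$X_\alpha$ under \eqref{layer}. Since $g_\sigma\in G_D$ and
$[G_D,G_{n-D}]\subset G_n$, we get
\begin{equation}\label{same}
y_\sigma^M=s_{\alpha(\sigma)}\quad\text{in }\ \G'/\G_n=G_{m_0}/G_n,
\qquad\text{for every }\sigma.
\end{equation}

The group $\G'/\G_n$ acts on the spectral sequence
\[ E^1_{a,b}=\bigoplus_{\sigma\in\G_n\backslash Y_a}H_b(\G_{n,\sigma})
\Longrightarrow H^{\G_n}_{a+b}(Y), \]
where $Y_a$ is the set of $a$-simplices. There are no orientation
characters, because the action preserves types. By \eqref{same},
$s_{\alpha(\sigma)}$ preserves the summand indexed by $\sigma$ and acts
on it as $y_\sigma^M$ does. By \eqref{cell}, this summand is killed by
$(s_{\alpha(\sigma)}-1)^r$ when $b<r$. The $s_\alpha$ commute, so
$\prod_\alpha(s_\alpha-1)^r$ kills $E^1_{a,b}$ for all $b<r$.

For $i<r$, the filtration on $H_i^{\G_n}(Y)$ has at most $r$ steps.
Hence $\prod_\alpha(s_\alpha-1)^{r^2}$ kills $H_i^{\G_n}(Y)$. The
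surjection of Lemma \ref{Y} is equivariant for $\G'/\G_n$, so the same
operator kills $H_i(\G_n)$. \qed

\section{Proof of centrality}

\subsection{Proof of Theorem \ref{local}}

Let $d$ be the rank of $\fL$ over $\Z_p$. If $X\neq0$ and $W$ is a
proper subspace of $\fL\otimes\Q_p$, the closed set
$\{g\in\mathcal G:\Ad(g)X\in W\}$ has empty interior. Otherwise the
orbit of $X$ under some open subgroup would span a proper subspace, and
that subspace would be a nonzero ideal.

Avoiding finitely many such sets at each step, we can choose
$g_1,\dots,g_d\in\mathcal G$ with the following property: for every map
$\phi:\{1,\dots,d\}\ra\{1,\dots,r\}$, the vectors
$\Ad(g_j)X_{\phi(j)}$, $1\leq j\leq d$, are linearly independent. Choose
$c_0$ so that each of the $r^d$ lattices which they span contains
$p^{c_0}\fL$.

Now fix $D$ and work in the commutative ring $\F_\ell[\fL/p^D\fL]$. Put
$x_{j,\alpha}=[\Ad(g_j)X_\alpha]-1$. Let $I_\phi$ be the ideal generated
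by the $d$ elements $x_{j,\phi(j)}$. It contains $[X]-1$ for every
$X\in p^{c_0}\fL$. Let $J$ be the ideal generated by the $d$ products
$\prod_\alpha x_{j,\alpha}$. We claim that
\[ \prod_\phi I_\phi\subset J. \]
A generator of the left side is a product of one factor
$x_{j,\phi(j)}$ for each $\phi$, where $j$ depends on $\phi$. Suppose
that for every $j$ there is an index $\psi(j)$ such that $x_{j,\psi(j)}$
is not among these factors. The factor chosen for $\phi=\psi$
contradicts this. So for some $j$ all the $x_{j,\alpha}$ occur, and the
claim follows.

A module as in the theorem is killed by $J^{dm}$. It is therefore killed
by $([X]-1)^{t}$ for every $X\in p^{c_0}\fL$, where $t=dmr^d$. Choose
$c_1$ with $p^{c_1}\geq t$. If $\ell=p$, then
$[p^{c_1}X]-1=([X]-1)^{p^{c_1}}$ kills the module. If $\ell\neq p$, then
$[X]$ is unipotent on the module and has order prime to $\ell$, so it
acts trivially. In both cases $c=c_0+c_1$ has the required property, and
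it does not depend on $D$. \qed

\subsection{Proof of Theorem \ref{main}}

\begin{lemma}\label{gain}
For all large $n$ and all $i<r$, the group $G_{n-r}$ acts trivially on
$H^i(\G_n)$.
\end{lemma}

\begin{proof}
The Lie algebra $\fg(K_v)$ is simple over $\Q_p$. Let $c$ be given by
Theorem \ref{local} for $\mathcal G=G_2$, the elements $X_\alpha$ of
\eqref{X}, and $m=r^2$. Apply Proposition \ref{operator} with $D=c+r$.
Since $G_2$ acts on $H_i(\G_n)$, the annihilator of this module in
$\F_\ell[\fL/p^D\fL]$ is stable under $\Ad(G_2)$. By Theorem
\ref{local}, $p^c\fL$ acts trivially. Under \eqref{layer} this subgroup
corresponds to $G_{n-r}/G_n$. The statement for cohomology follows by
duality.
\end{proof}

\begin{proposition}\label{tower}
For $i<r$, the space $\pi^i$ is finite and $G(K_v)$ acts trivially on it.
\end{proposition}

\begin{proof}
The case $i=0$ is clear. Assume the statement in degrees less than $i$.
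Let $n$ be large and let $x\in(\pi^i)^{G_n}=E_2^{0,i}(n)$, in the
notation of \eqref{HS}.

By the inductive hypothesis and \eqref{res}, restriction from $n$ to
$n+1$ is zero on $E_2^{a,b}$ when $a\geq1$ and $b<i$. It is then zero at
these positions on all later pages as well. The $i$ differentials
$d_2,\dots,d_{i+1}$ which leave the position $(0,i)$ all land in such
positions. So after $i$ restrictions $x$ survives all of them; that is,
$x$ comes from $H^i(\G_{n+i})$.

By Lemma \ref{gain}, $x$ is fixed by $G_{n+i-r}$, and this group
contains $G_{n-1}$. Hence $(\pi^i)^{G_n}=(\pi^i)^{G_{n-1}}$ for all
large $n$. Since $\pi^i$ is the union of these subspaces, some $G_n$
fixes all of it. The kernel of the action is thus open and normal, and
by Lemma \ref{simple} it is $G(K_v)$. Moreover, for large $n$, $\pi^i$ is the image of
the finite group $H^i(\G_{n+i})$.
\end{proof}

Passing to the limit over $U^v$, we find that $G(K_v)$ acts trivially on
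$\tH^i(\F_\ell)$ for $i<r$ and for every prime $\ell$.

For general $\Lambda$ we use induction on its order. Given a nonzero
proper subgroup $\Lambda'$, consider the exact sequence
\[ \tH^i(\Lambda')\ra\tH^i(\Lambda)\ra\tH^i(\Lambda/\Lambda'). \]
The group $G(K_v)$ acts trivially on the outer terms, so it acts on the
middle term through an abelian quotient. As it is perfect, this action
is trivial.

Finally, the groups $G(K_v)$, $v\notin S$, generate a dense subgroup of
$G(\A_S)$, and the stabilisers are open. This proves Theorem \ref{main},
and with it Corollary \ref{twice}. \qed

\section{Proofs of the corollaries}

\subsection{The choice of $E$}

We prove Corollary \ref{realrank}. If $G=SU(h)$ and $w$ splits in the
quadratic extension over which $h$ is defined, we take that extension
for $E$; the group $G$ splits over it. In the remaining cases $G$ has
two properties.

(a) {\it For every place $u$, the group $G$ is quasi-split over every
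quadratic field extension of $K_u$.} This is clear if $u$ is real. Let
$u$ be finite. In case (1), the forms of $G$ over $K_u$ are determined
by a class in $H^2(K_u,Z)$, where the centre $Z$ is trivial or $\mu_2$
\cite[Chapter 6]{PR1}. Every quadratic extension kills this class. In
cases (2) and (3), either $G$ is already quasi-split over $K_u$, or the
anisotropic part of the form is given by the quaternion division algebra
over $K_u$. Every quadratic extension splits that algebra.

(b) {\it Every distinguished orbit in the Tits index of $G$ over $K_w$
is also an orbit of ${\rm Gal}(\overline K/K)$ on the Dynkin diagram.}
In case (1) there are no diagram automorphisms. In case (2) both Galois
groups act through the involution of the diagram. In case (3), for a
form of even dimension, the two end vertices are distinguished only if
the anisotropic part over $K_w$ has dimension two, since $q$ is not
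hyperbolic there. Both Galois groups then exchange these two vertices.

By (b), the variety $\mathcal P$ of parabolic subgroups of the type of a
minimal parabolic $K_w$-subgroup is defined over $K$. Choose a quadratic
field extension $E$ in which $w$ splits, and in which none of the
finitely many other places where $G$ is not quasi-split does. Then $E$
is admissible. The variety $\mathcal P$ has a point over each completion
of $E$: above $w$ by definition, and elsewhere by (a).

Harder's theorem states that a projective homogeneous variety under a
semi-simple group over a number field has a rational point if it has a
point over every completion \cite[Satz 4.3.3]{Ha}. So
$\mathcal P(E)\neq\emptyset$. By (b) this gives
$\rank_EG\geq\rank_{K_w}G$, and equality holds because $E$ embeds in
$K_w$. \qed

\subsection{Growth of cohomology}

We prove Corollary \ref{growth}. We may assume that $r\geq 2$. Put
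$U_v=G(K_v)\cap SL_k(\cO_v)$.

We first check that, for fixed $a$, the dimension of $H^a(U_v)$ is
bounded independently of $v$. Only finitely many $v$ divide $\ell$, and
for these the dimension is finite \cite{La}. For the others, a Sylow
$\ell$-subgroup of $U_v$ embeds in $GL_k$ of the residue field and is
monomial over its algebraic closure. It thus has an abelian normal
subgroup of rank at most $k$ and index at most $k!$, which gives the
bound.

Let $T$ be the set of primes dividing $\fa$, and put $t=1+|T|$ and
$U_T=\prod_{v\in T}U_v$. By the K\"unneth formula,
$\dim H^a(U_T)=O(t^a)$. Let $U_T(\fa)\subset U_T$ be the congruence
subgroup of level $\fa$. Its factors at places prime to $\ell$ have no
cohomology in positive degrees. Each factor above $\ell$ contains one of
the groups $G_n$ as a normal subgroup of bounded index. Hence
$\dim H^a(U_T(\fa))=O(1)$.

Let $\pi_T^b$ be the direct limit of $H^b(\G(\mathfrak b))$ over the
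ideals $\mathfrak b$ supported in $T$. For each $v\in T$ it is a direct
limit of spaces $\pi^b$ as in Proposition \ref{tower}. So $U_T$ acts
trivially on it when $b<r$. As in \eqref{HS}, there are spectral
sequences
\[ H^a(U_T,\pi_T^b)\Rightarrow H^{a+b}(\G(\cO_S)),\qquad
H^a(U_T(\fa),\pi_T^b)\Rightarrow H^{a+b}(\G(\fa)). \]
For $b<r$, the first of these gives
\[ \dim\pi_T^b\leq\dim H^b(\G(\cO_S))
+\sum_{a=2}^{b+1}\dim H^a(U_T)\,\dim\pi_T^{b+1-a}. \]
Since $a+2(b+1-a)\leq2b$ for $a\geq2$, induction yields
$\dim\pi_T^b=O(t^{2b})$. The second spectral sequence now gives
$\dim H^i(\G(\fa))=O(t^{2i})$ for $i<r$. \qed

\subsection{Hecke operators}

We prove Corollary \ref{hecke}. The first assertion is clear in degree zero, so assume that $r\geq 2$. Let $v$ be one of the places used to
define $\mathbb T$, and write the level of $\G$ as $U_vU^v$, with $U_v$
hyperspecial. The spectral sequence
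\[ H^a(U_v,\pi^b)\Longrightarrow H^{a+b}(\G) \]
is equivariant for the Hecke operators at $v$ (see \cite[Section 2]{NT}).
For $b<r$ the module $\pi^b$ is trivial, by Proposition \ref{tower}.

We claim that a double coset operator $T=U_vgU_v$ acts on $H^a(U_v)$ by
its degree. By the Cartan decomposition we may take $g=\lambda(\varpi)$,
where $\varpi$ is a uniformiser and $\lambda$ is a cocharacter of the
reductive model of $G$ over $\cO_v$. Let $Z_\lambda$ be the centraliser
of $\lambda$. The groups $U_v\cap gU_vg^{-1}$ and $Z_\lambda(\cO_v)$ are
both extensions, by pro-$p$ groups, of the group of points of
$Z_\lambda$ over the residue field. As $\ell\neq p$, restriction from
the first to the second is an isomorphism on cohomology. Since $g$
centralises $Z_\lambda(\cO_v)$, the two maps
$H^a(U_v)\ra H^a(U_v\cap gU_vg^{-1})$ agree. So $T$ is restriction
followed by corestriction, which is multiplication by $\deg T$.

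It follows that $T-\deg T$ is nilpotent on $H^i(\G)$ for $i<r$. This
proves the first assertion.

In case (1), $\G$ acts freely on the Bruhat--Tits building of $G(K_w)$.
This building is contractible of dimension $\rank_{K_w}G$, so there is
no cohomology above that degree. Corollary \ref{realrank} and the first
assertion dispose of the lower degrees.

In case (2), take $E=K\times K$, so that $r=4$. The locally symmetric
space $X$ of $\G$ is an orientable manifold of dimension $10$. The ideal
$\fm_0$ occurs in $H^0$ of the boundary, so $\fm\neq\fm_0$ and
$H^i(X)_\fm=0$ for $i<4$. By the hypothesis on $\fm$, we have
$H^i(X)_\fm=H^i_c(X)_\fm$. Poincar\'e duality identifies this space with
the dual of $H^{10-i}(X)_{\fm^\vee}$, where $\fm^\vee$ is the image of
$\fm$ under the involution $g\mapsto g^{-1}$ of $\mathbb T$. This
involution preserves degrees, so $\fm^\vee\neq\fm_0$. Hence
$H^i(X)_\fm=0$ for $i>6$. \qed

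\begin{thebibliography}{ABFG}

\bibitem[ABFG]{ABFG} M. Abert, N. Bergeron, M. Fr\k{a}czyk and
D. Gaboriau, On homology torsion growth, arXiv:2106.13051.

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, {\it Buildings}, Graduate
Texts in Mathematics 248, Springer, 2008.

\bibitem[BaS]{BaS} U. Bader and R. Sauer, Higher Kazhdan property and
unitary cohomology of arithmetic groups, arXiv:2308.06517.

\bibitem[BGHS]{BGHS} C. D. Bennett, R. Gramlich, C. Hoffman and
S. Shpectorov, Curtis--Phan--Tits theory, in {\it Groups, combinatorics
and geometry (Durham, 2001)}, World Scientific, 2003.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, Cohomologie d'immeubles et de
groupes $S$-arithm\'etiques, Topology 15 (1976), 211--232.

\bibitem[BT]{BT} A. Borel and J. Tits, Groupes r\'eductifs, Publ. Math.
IH\'ES 27 (1965), 55--150.

\bibitem[BW]{BW} A. Borel and N. Wallach, {\it Continuous cohomology,
discrete subgroups, and representations of reductive groups}, second
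edition, Amer. Math. Soc., 2000.

\bibitem[CE]{CE} F. Calegari and M. Emerton, Homological stability for
completed homology, Math. Ann. 364 (2016), 1025--1041.

\bibitem[CG]{CG} F. Calegari and D. Geraghty, Modularity lifting beyond
the Taylor--Wiles method, Invent. Math. 211 (2018), 297--433.

\bibitem[CV]{CV} F. Calegari and A. Venkatesh, {\it A torsion
Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).

\bibitem[CS]{CS} A. Caraiani and P. Scholze, On the generic part of the
cohomology of compact unitary Shimura varieties, Ann. of Math. 186
(2017), 649--766.

\bibitem[Fr]{Fr} M. Fr\k{a}czyk, Growth of mod-2 homology in higher-rank
locally symmetric spaces, Duke Math. J. 171 (2022), 247--271.

\bibitem[FMW]{FMW} M. Fr\k{a}czyk, S. Mellick and A. Wilkens,
Poisson--Voronoi tessellations and fixed price in higher rank,
arXiv:2307.01194.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers and O. Randal-Williams,
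$E_\infty$-cells and general linear groups of infinite fields,
arXiv:2005.05620.

\bibitem[Ga]{Ga} H. Garland, $p$-adic curvature and the cohomology of
discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973),
375--423.

\bibitem[Ha]{Ha} G. Harder, Bericht \"uber neuere Resultate der
Galoiskohomologie halbeinfacher Gruppen, Jber. Deutsch. Math.-Verein. 70
(1967/68), 182--216.

\bibitem[Ho]{Ho} R. Howe, Kirillov theory for compact $p$-adic groups,
Pacific J. Math. 73 (1977), 365--381.

\bibitem[La]{La} M. Lazard, Groupes analytiques $p$-adiques, Publ. Math.
IH\'ES 26 (1965).

\bibitem[MR]{MR} J. J. Millson and M. S. Raghunathan, Geometric
construction of cohomology for arithmetic groups I, Proc. Indian Acad.
Sci. Math. Sci. 90 (1981), 103--123.

\bibitem[Mo]{Mo} N. Monod, On the bounded cohomology of semi-simple
groups, $S$-arithmetic groups and products, J. reine angew. Math. 640
(2010), 167--202.

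\bibitem[NT]{NT} J. Newton and J. A. Thorne, Torsion Galois
representations over CM fields and Hecke algebras in the derived
category, Forum Math. Sigma 4 (2016), e21.

\bibitem[PR1]{PR1} V. Platonov and A. Rapinchuk, {\it Algebraic groups
and number theory}, Academic Press, 1994.

\bibitem[PR2]{PR2} G. Prasad and A. S. Rapinchuk, Developments on the
congruence subgroup problem after the work of Bass, Milnor and Serre,
arXiv:0809.1622.

\bibitem[R1]{R1} M. S. Raghunathan, On the congruence subgroup problem,
Publ. Math. IH\'ES 46 (1976), 107--161.

\bibitem[R2]{R2} M. S. Raghunathan, On the congruence subgroup problem
II, Invent. Math. 85 (1986), 73--117.

\bibitem[Ra]{Ra} A. S. Rapinchuk, The congruence subgroup property for
$S$-arithmetic subgroups of simple algebraic groups when $S$ has
positive Dirichlet density, arXiv:2603.27472.

\bibitem[Se]{Se} J.-P. Serre, Le probl\`eme des groupes de congruence
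pour $SL_2$, Ann. of Math. 92 (1970), 489--527.

\bibitem[V]{V} T. N. Venkataramana, Centrality of the congruence
subgroup kernel of higher rank non-uniform arithmetic groups,
arXiv:2108.09006.

\end{thebibliography}

\end{document}
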